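\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section} \numberwithin{lemma}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsa}{\lessapprox}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[One-level density of all elliptic curves]{One-level density of the family of all elliptic curves with support up to $4/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
David, Huynh and Parks deduced from the ratios conjectures a closed formula, with lower order terms, for the one-level density of the family of all elliptic curves. We prove this formula, with a power saving, for test functions whose Fourier transform is supported in $(-4/5,4/5)$. No hypothesis is needed when Weierstrass equations are counted with a smooth weight. For minimal equations counted with a sharp cutoff, we assume only the Riemann Hypothesis for the L-functions of the family. The leading term was known for support in $(-7/10,7/10)$ unconditionally, and in $(-7/9,7/9)$ under GRH. The main step is a mean square estimate for sums of Kloosterman sums to square moduli.
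\end{abstract}

\maketitle

\section{Introduction}

According to Katz and Sarnak \cite{KS}, the zeroes near the central point in a family of L-functions behave like the eigenvalues near $1$ in a classical compact group. For an elliptic curve $E/\QQ$, write the non-trivial zeroes of the normalised L-function $L(s,E)$ as $1/2+i\gamma_E$, with $\gamma_E$ possibly complex. Let $\psi$ be an even Schwartz function such that $\widehat\psi(u)=\int\psi(x)e(-ux)\,dx$ is supported in $[-\sigma,\sigma]$, and put
\begin{equation}\label{defD}
D(E,\phi)=\sum_{\gamma_E}\phi(\gamma_E),\qquad \phi(t)=\psi\Big(\frac{t\log X}{2\pi}\Big).
\end{equation}
The average of $D(E,\phi)$ over the curves $y^2=x^3+ax+b$ with $a\ll X^{1/3}$ and $b\ll X^{1/2}$ should tend to $\int\psi\,\mathcal W(O)$, where $\mathcal W(O)=1+\frac12\delta_0$ is the orthogonal density.

This has been confirmed only when $\sigma$ is restricted. The work of Brumer \cite{Br} and of Heath-Brown \cite{HB} on average ranks covers $\sigma<5/9$ and $\sigma<2/3$ respectively. Young \cite{Y} reached $\sigma<7/9$ under GRH, notably for Dirichlet L-functions, and Baier and Zhao \cite{BZ} obtained $\sigma<7/10$ unconditionally. These are the largest ranges that we know of in the literature. David, Huynh and Parks \cite[Theorem 2.9]{DHP} assumed instead GRH and the ratios conjectures of \cite{CFZ}, and obtained a formula which contains all the lower order terms.

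In Section \ref{family} we establish their formula for every $\sigma<4/5$, without the ratios conjectures. Theorem \ref{main} is unconditional. As in \cite{Y,BZ}, it counts equations with a smooth weight, whether or not they are minimal. Theorem \ref{mainGRH} treats exactly the family of \cite{DHP}, assuming GRH for the functions $L(s,E)$.

We start from Young's use of Poisson summation and reciprocity, but we do not look for cancellation in the sum over primes. We bound the mean square over $p$ of the average trace of Frobenius (Theorem \ref{meansquare}). In Section \ref{reduction} this average is expressed through Kloosterman sums to square moduli, by an elementary relative of the identity of Duke and Iwaniec \cite{DI}. Opening the square leads to close pairs of fractions with square denominators, as in Zhao's large sieve \cite{Z}. In Section \ref{kloosterman}, a second reciprocity turns these pairs into phases $e((\ell_1^3t^2+\ell_2^3\bar t^2)/c)$. In Section \ref{arcs} we linearise these phases on short arcs and solve a spacing problem, in the spirit of Bombieri and Iwaniec \cite{BI}. A similar linearisation occurs in the work of Elkies and McMullen \cite{EM}.

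The full conjecture, with no restriction on $\sigma$, remains open, as does the range $\sigma<1$. One does not expect a mean square estimate to go past $5/6$, because the family has about $X^{5/6}$ members. We do not obtain the error term $O(X^{-1/2+\eps})$ stated in \cite{DHP}, and we do not treat the one-parameter family studied there.

\medskip
\noindent{\bf Notation.} We write $U\lsa V$ if $U\ll X^\eps V$, where $\eps>0$ is arbitrarily small and may change from line to line. All parameters are at most $X^{O(1)}$, and we use the divisor bound freely. A quantity is \emph{negligible} if it is $O(X^{-j})$ for all $j$. A smooth function is \emph{flat} if every fixed product of the operators $x_i\partial/\partial x_i$ sends it to a function which is $\lsa1$. We write $x\sim Y$ for $Y\le x<2Y$, and $\Av$ for a mean value. A star restricts a sum to invertible residues. Auxiliary letters are local to each section.

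\section{The family of all elliptic curves}\label{family}

Fix $a_0,b_0$ with $3\nmid a_0$ and $2\nmid b_0$. Let $\mathcal E$ be the set of pairs $(a,b)\equiv(a_0,b_0)\bmod 6$, and let $E=E_{a,b}$ be the curve $y^2=x^3+ax+b$. These equations are non-singular and minimal at $2$ and $3$, and the Euler factors at $2$ and $3$ are constant on $\mathcal E$. The family of \cite{DHP} is
\[
\F(X)=\{E_{a,b}:(a,b)\in\mathcal E,\ |a|\le X^{1/3},\ |b|\le X^{1/2},\ p^4\mid a\Rightarrow p^6\nmid b\},
\]
and $\langle\cdot\rangle_\F$ denotes the average over it. For $w\in C_c^\infty(\RR^2)$ put $w_X(a,b)=w(aX^{-1/3},bX^{-1/2})$. When $w\ge0$ and $w\neq0$, we write $\langle\cdot\rangle_w$ for the average over $\mathcal E$ with weight $w_X$.

Let $-\frac{L'}{L}(s,E)=\sum\Lambda_E(n)n^{-s}$, so that $|\Lambda_E(p^j)|\le2\log p$. For $p\ge5$, let $\Lambda_{a,b}(p^j)$ be the corresponding coefficient computed from the given equation modulo $p$. It equals $\Lambda_E(p^j)$ if the equation is minimal at $p$, and is $0$ otherwise. In particular $\Lambda_{a,b}(p)=\lambda_{a,b}(p)\log p$, where
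\[
\lambda_{a,b}(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\Big(\frac{x^3+ax+b}{p}\Big).
\]
We put $\overline\Lambda(p^j)=(1-p^{-10})^{-1}\Av_{a,b\bmod p}\Lambda_{a,b}(p^j)$ for $p\ge5$, and $\overline\Lambda(p^j)=\Lambda_E(p^j)$ for $p=2,3$.

Let $p\ge5$. Then $\overline\Lambda(p)=0$. If $p\nmid a$, the congruence $x^3+ax\equiv y^3+ay \bmod p$ has $2p+O(1)$ solutions. Hence $\Av_b\lambda_{a,b}(p)^2=1+O(1/p)$, and
\begin{equation}\label{squares}
\Av_{b\bmod p}\Lambda_{a,b}(p^2)=-\log p+O(p^{-1}\log p)\qquad(p\nmid a).
\end{equation}
It follows that
\begin{equation}\label{defA}
-\sum_n\frac{\overline\Lambda(n)}{n^{1/2+r}}=-\frac{\zeta'}{\zeta}(1+2r)+A_\alpha(r,r),
\end{equation}
where the Dirichlet series $A_\alpha(r,r)$ converges absolutely for ${\rm Re}(r)>-1/6$. This is the function so denoted in \cite{DHP}, because the left side of \eqref{defA} is the derivative in $\alpha$, at $\alpha=\gamma=r$, of their Euler product $H(\alpha,\gamma)$.

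\begin{theorem}\label{main}
Let $1/2\le\sigma<4/5$, let $\phi$ be as in \eqref{defD}, and put $\delta=\min(1-\frac{5\sigma}4,\frac5{24}-\frac\sigma4)>0$. Then, unconditionally,
\begin{align*}
\langle D(E,\phi)\rangle_w=\frac1{2\pi}\int_{-\infty}^\infty&\phi(t)\bigg[2\Big\langle\log\frac{\sqrt{N_E}}{2\pi}\Big\rangle_w+\frac{\Gamma'}{\Gamma}(1+it)+\frac{\Gamma'}{\Gamma}(1-it)\\
&-2\frac{\zeta'}{\zeta}(1+2it)+2A_\alpha(it,it)-\frac1{it}\bigg]dt+\frac{\phi(0)}2+O(X^{-\delta+\eps}).
\end{align*}
\end{theorem}

\begin{theorem}\label{mainGRH}
Assume GRH for the functions $L(s,E)$, and let $\sigma<4/5$. Then the formula of Theorem \ref{main} holds for $\langle\cdot\rangle_\F$, with some $\delta=\delta(\sigma)>0$. So does the formula of \cite[Theorem 2.9]{DHP}, which has additional terms involving the root numbers.
\end{theorem}

Both results follow from the next estimate, whose proof occupies Sections \ref{reduction}--\ref{arcs}.

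\begin{theorem}\label{meansquare}
Let $w\in C_c^\infty(\RR^2)$ and $4\le P\le X^{4/5}$. Let $(a,b)$ run over any fixed class modulo $6$. Then
\[
\sum_{p\sim P}\Big|X^{-5/6}\sum_{a,b}w_X(a,b)\lambda_{a,b}(p)\Big|^2\lsa P^{1/2}X^{-5/12}+P^{5/2}X^{-2}.
\]
\end{theorem}

\begin{lemma}\label{primesum}
With $\sigma$ and $\delta$ as in Theorem \ref{main},
\[
\sum_{n\le X^\sigma}\frac1{\sqrt n}\Big|\sum_{(a,b)\in\mathcal E}w_X(a,b)\big(\Lambda_E(n)-\overline\Lambda(n)\big)\Big|\lsa X^{5/6-\delta}.
\]
\end{lemma}

\begin{proof}
Only $n=p^j$ with $p\ge5$ contribute. We have $\Lambda_E(p^j)=\sum_i\Lambda_{a/p^{4i},b/p^{6i}}(p^j)$, where $i\ge0$ is such that the subscripts are integers; they then lie in $\mathcal E$. We compare the average of the $i$-th term with $p^{-10i}\Av_{a,b\bmod p}\Lambda_{a,b}(p^j)$.

If $p^{4i+1}\le X^{1/3-\eps}$, the difference is negligible by Poisson summation. Suppose that $p^{4i+1}>X^{1/3-\eps}$. If $i\ge1$, both quantities are $O(p^{-10i}\log p)$, since $ab\ne0$. If $i=0$ and $j\ge2$, then $j=2$ and $p\le X^{2/5}$. The sum over $b$ can then be completed, and the difference is $O(p^{-1}\log p)$ by \eqref{squares}. These two cases contribute $\lsa X^{5/6-1/3}$. For $i=0$ and $j=1$ we apply Cauchy's inequality and Theorem \ref{meansquare} in dyadic ranges.
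\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the explicit formula \cite[Theorem 5.12]{IK}, $D(E,\phi)$ is the sum of the conductor and gamma terms in the statement and of
\[
-\frac2{\log X}\sum_n\frac{\Lambda_E(n)}{\sqrt n}\widehat\psi\Big(\frac{\log n}{\log X}\Big).
\]
By Lemma \ref{primesum} we may replace $\Lambda_E$ by $\overline\Lambda$ on average. The last sum then becomes the integral of \eqref{defA} against $\phi(-ir)\,dr/\pi i$ on a line ${\rm Re}(r)=c>0$. The polar part $1/2r$ contributes $\phi(0)/2$, since $\phi$ is even. We move the rest to ${\rm Re}(r)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGRH}]
Let $\mathcal P(E)$ be the sum over $n$ above, with $\Lambda_E-\overline\Lambda$ in place of $\Lambda_E$. Under GRH we have $D(E,\phi)\ll\log X$, and so $\mathcal P(E)\ll\log X$.

Choose $w$ supported in $[-2,2]^2$, equal to the indicator of $[-1,1]^2$ outside an $X^{-\eta}$-neighbourhood of the boundary, and with $\|w\|_{C^j}\ll X^{j\eta}$. Sieving for minimality gives
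\[
\sum_{E\in\F(X)}\mathcal P(E)=\sum_{\substack{d\le X^\eta\\(d,6)=1}}\mu(d)\sum_{(a,b)\in\mathcal E}w_{X/d^{12}}(a,b)\mathcal P(E_{a,b})+O(X^{5/6-\eta+\eps}).
\]
By the uniform boundedness principle, the constant in Lemma \ref{primesum} is $O(\|w\|_{C^j})$ for some $j$. We apply that lemma to $X/d^{12}$ with a fixed exponent between $\max(\sigma,1/2)$ and $4/5$, and take $\eta$ small. This proves the first assertion.

The additional terms in \cite[Theorem 2.9]{DHP} are the average of
\[
-\frac{\omega_E}{\pi i}\int_{(1/10)}\Big(\frac{\sqrt{N_E}}{2\pi}\Big)^{-2r}\frac{\Gamma(1-r)}{\Gamma(1+r)}\zeta(1+2r)A(-r,r)\phi(-ir)\,dr.
\]
Here $\omega_E=\pm1$, and $A(-r,r)$ is an absolutely convergent Euler product \cite[Theorem 2.2]{DHP}, so this is $O((X^\sigma/N_E)^{1/10})$. Duke and Kowalski \cite{DK} proved that there are $O(Y^{1+\eps})$ elliptic curves over $\QQ$ of conductor at most $Y$. The average is therefore $\lsa X^{(\sigma-5/6)/10}$.
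\end{proof}

\begin{corollary}
If $\sigma<4/5$, then $\langle D(E,\phi)\rangle_w\to\widehat\psi(0)+\frac12\psi(0)$ as $X\to\infty$. Under GRH, the same holds for $\langle\cdot\rangle_\F$.
\end{corollary}

\begin{proof}
We need the conductor condition $\langle\log N_E\rangle=(1+o(1))\log X$ (compare \cite[Lemma 5.1]{Y}). The upper bound holds because $N_E$ divides the discriminant $\Delta$. Conversely, each prime $p\mid\Delta$ with $p\nmid6(a,b)$ divides $N_E$. The higher powers of such primes contribute to $\langle\log|\Delta|\rangle$ at most
\[
\ll\sum_{j\ge2,\ p^j\ll X}(p^{-j}+X^{-1/2})\log p\ll1 .
\]
Outside a set of arbitrarily small density, $X/|\Delta|$ is bounded, and so is the part of $\Delta$ composed of primes dividing $6(a,b)$.
\end{proof}

Theorem \ref{meansquare} allows all classes modulo $6$. It therefore also bounds the sum over primes in \cite[Section 2]{BZ}, and replaces $7/10$ by $4/5$ in \cite[Theorem 1]{BZ}.

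\section{Reduction to Kloosterman sums}\label{reduction}

We deduce Theorem \ref{meansquare} from a general inequality. Let $P,K,L\ge1$. Let $g,r,Q$ be positive integers such that $(g,r)=1$ and every prime factor of $2gr$ divides $Q$. Let $\eta$ be identically $1$ or, if $9\mid g$, any character modulo $3$. Put
\[
\Theta=\frac{(L^3P/r)^{1/2}}{gK^2},\qquad L_1^3=L^3+\frac{rg^2K^4}{P}.
\]
For each $\ell\sim L$, let $\chi_\ell$ be a Dirichlet character modulo $Q\ell$, and let
\[
\Psi_\ell(n,k)=U_\ell(n,k)\,e\big(\theta_\ell(n/P)^{1/2}(K/k)^2\big),
\]
where $\theta_\ell$ is real, $|\theta_\ell|\asymp\Theta$, and $U_\ell$ is flat and supported on $n\asymp P$, $k\asymp K$. With a fixed choice of sign, put
\[
S(n)=\sum_{\ell\sim L}\sum_k\chi_\ell(k)\Psi_\ell(n,k)\sideset{}{^*}\sum_{b\bmod gk^2}\eta(b)\,e\Big(\frac{bn\pm\ell^3\overline{rb}}{gk^2}\Big).
\]

\begin{theorem}\label{klo}
We have
\[
\sum_{n\in\ZZ}|S(n)|^2\lsa P\Big(gK^3L+gK^2L_1^{7/2}+\frac{Q^{3/4}KL_1^{23/4}}{(1+\Theta)^{1/2}}\Big).
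\]
\end{theorem}

The passage from cubic sums to Kloosterman sums is given by the following lemma.

\begin{lemma}\label{cubic}
Let $q$ be powerful, with $3\nmid q$ or $3^8\mid q$, and let $q'$ be its part prime to $3$. Let $(n,q)=1$, and let $\omega$ have period $(6,q)$, with $|\omega|\le1$. The sum
\[
\sideset{}{^*}\sum_{h\bmod q}\omega(h)\,e\Big(\frac{h^3\bar n-mh}q\Big)
\]
vanishes unless $m\equiv3\mu\bmod q$ with $(\mu,q)=1$. In that case it equals $\sum^*_{b}\omega'(b)e((bn+\mu^3\bar b)/q)$. Here $\omega'\ll1$ has period $(3,q)$, and depends only on $\omega$, $q/q'$, $q'\bmod3$ and $\mu\bmod(3,q)$.
\end{lemma}

\begin{proof}
The sum is $q^{-1}\sum_bG(b)e(-bn/q)$, where
\[
G(b)=\sideset{}{^*}\sum_{h,n\bmod q}\omega(h)\,e\Big(\frac{h^3\bar n-mh+bn}q\Big).
\]
This factors over the prime powers $p^j\|q$. Let $i=\lfloor j/2\rfloor$. Shifting $h$ and $n$ by multiples of $p^{j-i}$ shows that only the solutions of $3h^2\equiv mn$ and $h^3\equiv bn^2\bmod p^i$ contribute. Hence $b$ is a unit, and $m=3\mu$ with $\mu$ a unit.

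Substitute $h=\mu^2\bar b(1+x)$ and $n=\mu^3\bar b^2(1+y)$. The numerator becomes
\[
\mu^3\bar b\Big(-1+\frac{y^2-3xy+3x^2+x^3}{1+y}\Big).
\]
We may restrict to $x\equiv y\equiv0$ modulo $p^i$, or modulo $3^{i-1}$ if $p=3$. There $\omega$ is constant, and the terms of degree at least $3$ vanish modulo $p^j$. What remains is a Gauss sum for the norm form $y^2-3xy+3x^2$ of $\QQ(\sqrt{-3})$. For $p\ne3$ it equals $(\frac p3)^jp^j$. For $p=3$ it is trivially $O(3^j)$, and it depends on the unit multiplying the form only up to squares, that is, modulo $3$. Thus $G(b)=q\,\omega'(-b)e(-\mu^3\bar b/q)$, with $\omega'$ as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meansquare}]
We fix $p$ modulo $12$. Evaluating a Gauss sum in $b$ and then summing over $a$, as in \cite[Section 5]{Y}, we get
\[
\sum_{a,b\bmod p}\lambda_{a,b}(p)e\Big(\frac{ha+kb}p\Big)=\epsilon_p\,p\Big(\frac kp\Big)e\Big(\frac{-h^3\bar k^2}p\Big),\qquad|\epsilon_p|=1.
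\]
By Poisson summation modulo $6p$, the expression inside the square in Theorem \ref{meansquare} has absolute value $|F(p)|/36p$, where
\[
F(p)=\sum_{h,k}\omega_1(h)\omega_2(k)\Big(\frac kp\Big)e\Big(\frac{-h^3\overline{6k^2}}p\Big)\widehat w\Big(\frac{hX^{1/3}}{6p},\frac{kX^{1/2}}{6p}\Big)
\]
and $\omega_1,\omega_2$ are additive characters modulo $6$. Put $K_0=PX^{-1/2}$ and $L_0=PX^{-2/3}$, so that $K_0^4=PL_0^3$. The two signs of $k$ are treated alike, so we restrict smoothly to $0<k\asymp Y$, with $Y\lsa K_0$. By reciprocity and Poisson summation in $h$,
\[
F(p)=\sum_k\omega_2(k)\Big(\frac kp\Big)\sum_{m\in\ZZ}\mathcal C(m,p,k)\,\mathcal I(m,p,k),
\]
where
\begin{align*}
\mathcal C(m,p,k)&=\Av_{h}\omega_1(h)e\Big(\frac{h^3\bar p-mh}{6k^2}\Big),\\
\mathcal I(m,n,k)&=\int\widehat w\Big(\frac{hX^{1/3}}{6n},\frac{kX^{1/2}}{6n}\Big)e\Big(\frac{mh-h^3/n}{6k^2}\Big)dh.
\end{align*}
Integration by parts lets us discard $|m|>X^\eps L_0$. The substitution $h=(6k^2n)^{1/3}x$ turns $\mathcal I$ into an Airy integral with flat amplitude. Let $n\asymp P$ and $|m|\asymp Z$, and put $\Theta_0=(Z^3P)^{1/2}/Y^2$. Stationary phase, or integration by parts if $\Theta_0\le1$, gives
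\begin{equation}\label{airy}
\mathcal I=\mathcal A\sum_\pm U_{m}^{\pm}(n,k)\,e\Big(\pm\frac{(|m|^3n)^{1/2}}{3^{5/2}k^2}\Big),\qquad\mathcal A=\frac{(PY^2)^{1/3}}{(1+\Theta_0)^{1/6}},
\end{equation}
with $U_m^\pm$ flat. This includes $m=Z=0$.

\medskip\noindent\emph{The terms $m=0$.} Write $k=k_0\kappa$, where $\kappa$ is the product of the primes $\ge5$ which divide $k$ exactly once. Then $\mathcal C=\kappa^{-1}\mathcal C_0(p\kappa^2)$, with $\mathcal C_0(n)=\Av_h\omega_1(h)e(h^3\bar n/6k_0^2)$. The function $\mathcal C_0$ is invariant under $n\mapsto nx^3$ for units $x\equiv1\bmod6$. It is therefore a combination of $\lsa1$ characters, with coefficients at most $c(k_0)=\max|\mathcal C_0|$.

By the standard bounds for cubic Gauss sums, the factor of $c(k_0)$ at a prime power $\pi^j\|k_0$ is $O(\pi^{-2j/3})$, and it is $O(\pi^{-3/2})$ when $j=2$. Hence $\sum_{k_0\ll Y}k_0^{1/4}c(k_0)\lsa1$. We separate $p$ from $\kappa$ in \eqref{airy} by Mellin inversion, and apply the large sieve to the characters $(\frac{\cdot}{\kappa})$, noting that $Y^2\le P$. The contribution to $\sum_p|F(p)|^2$ is
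\[
\lsa\frac{P(PY^2)^{2/3}}Y\Big(\sum_{k_0\ll Y}k_0^{1/2}c(k_0)\Big)^2\lsa P^{5/3}K_0^{5/6}=P^2\cdot P^{1/2}X^{-5/12}.
\]

\medskip\noindent\emph{The terms $m\ne0$.} We split $\mathcal C$ according to $d=(h^3,6k^2)$. Let $d_0$ be the least integer with $d\mid d_0^3$, let $d_1=d_0^3/d$, and let $\rho$ be the radical of $6d$. Write now $k=k_0\kappa$, with $k_0\mid\rho^\infty$ and $(\kappa,\rho)=1$. For each $\rho$ there are $\lsa1$ pairs $(d,k_0)$, and we fix one.

Write $6k_0^2/d=sg$. Here $s$ is the product of the primes other than $3$ which divide this number exactly once, multiplied by its $3$-part if that is less than $3^8$. We must have $(d_1,sg)=1$. Consequently a prime $\pi\ge5$ dividing $d$ satisfies $\pi^2\mid d$. If also $\pi\mid s$, then its exponent in $d$ is a multiple of $3$, and $\pi^2\mid k_0$. Hence
\begin{equation}\label{sizes}
\rho\ll d_0,\qquad d_0^2s\ll d,\qquad\rho s\ll k_0.
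\end{equation}
Replacing $h$ by $d_0h$, we see that this part of $\mathcal C$ is
\begin{equation}\label{piece}
\frac1{d_0}\Av_h\mathbf 1_{(h,sg\kappa)=1}\,\omega_1(d_0h)\,e\Big(\frac{d_1h^3\bar p-hmd_0/d}{sg\kappa^2}\Big).
\end{equation}

Let $\iota$ and $\iota_0$ be the largest divisors of $18$ and of $6$ which are prime to $g$. Then \eqref{piece} vanishes unless $m_0=\iota_0md_0/d$ is an integer. In that case the mean factors into a mean modulo $\iota_0s$ and a mean modulo $g\kappa^2$.

In the first factor we replace $h$ by $\kappa^2h$, and expand the cubic exponential in characters $\vartheta\bmod s$. We obtain $\sum_\vartheta c_\vartheta(m_0)\overline\vartheta(p)\vartheta^4(\kappa)$. The factor of $c_\vartheta(m_0)$ at a prime $\pi\ge5$ dividing $s$ is a product of two normalised Gauss sums. It is $O(1/\pi)$, except for at most three characters modulo $\pi$, for which it is $O(1)$. So $\sum_\vartheta\max_{m_0}|c_\vartheta(m_0)|\lsa1$.

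To the second factor we apply Lemma \ref{cubic}, with $n=sp\overline{d_1}$ and $3\mu=m_0\overline{\iota_0s}$. It vanishes unless $\ell=\iota md_0/3d$ is an integer prime to $g\kappa$. After rescaling $b$, it is then
\[
\frac1{g\kappa^2}\sideset{}{^*}\sum_{b\bmod g\kappa^2}\omega'(b)\,e\Big(\frac{bp+\ell^3\overline{rb}}{g\kappa^2}\Big),\qquad r=\iota^3s^2d_1,
\]
with $\omega'$ independent of $\kappa$ and $p$. This sum vanishes unless $pr\ell$ is a square modulo $\kappa$. By quadratic reciprocity we may therefore replace $(\frac\kappa p)$ by $(\frac{\pm r\ell}\kappa)$, where $\pm p\equiv1\bmod4$.

We expand $\omega'(b)$ and $\omega_2(k_0\kappa)$ in multiplicative characters, fix the sign of $\ell$, and take $|\ell|\sim L$. Our part of $F(p)$ is now a combination, with total mass $\lsa1$, of expressions $\mathcal A\,S(p)/(d_0gK^2)$ multiplied by unimodular functions of $p$. The sums $S$ are those of Theorem \ref{klo}, with $\kappa$ as the variable $k$ and with
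\[
Q=4\cdot3^7\rho,\quad K\asymp\frac Y{k_0},\quad gK^2\asymp\frac{Y^2}{ds},\quad L\asymp\frac{d_0Z}d,\quad\Theta\asymp\Theta_0,\quad L_1\asymp\frac{d_0Z_1}d.
\]
Here $Z_1^3=Z^3+Y^4/P\lsa L_0^3$. Note that $Y^2(1+\Theta_0)\asymp(PZ_1^3)^{1/2}$ and $\mathcal A^2\asymp Y^2(P/Z_1)^{1/2}$. We extend the sum over $p$ to all integers. By Theorem \ref{klo}, the sum of squares of our part is
\[
\lsa\frac{ds}{d_0^2}\frac{P^{3/2}}{Z_1^{1/2}}\bigg(\frac{d_0YZ}{dk_0}+\Big(\frac{d_0Z_1}d\Big)^{7/2}+\frac{\rho^{3/4}(ds)^{1/2}}{(PZ_1^3)^{1/4}}\Big(\frac{d_0Z_1}d\Big)^{23/4}\bigg).
\]
By \eqref{sizes} this is
\[
\lsa\frac{P^{3/2}K_0L_0^{1/2}+P^{3/2}L_0^3+P^{5/4}L_0^{9/2}}{\rho^2}
=\frac{P^2}{\rho^2}\Big(\frac P{X^{5/6}}+\frac{P^{5/2}}{X^2}+\frac{P^{15/4}}{X^3}\Big).
\]
Since $\sum\rho^{-1}\lsa1$ and $P\le X^{4/5}$, Minkowski's inequality completes the proof.
\end{proof}

\section{Kloosterman sums to square moduli}\label{kloosterman}

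The proof of Theorem \ref{klo} rests on an estimate for sums over the fractions $t/c$ in a short arc. Let $f,Q\ge1$ and $u$ be integers, let $\zeta\in\RR$, and let $L,C,M\ge1$ satisfy
\begin{equation}\label{hyp}
C\le M,\qquad fC^2\le L^3M.
\end{equation}
Let $\varpi(t,c)$ have period $f$ in both variables, with $|\varpi|\le1$, and vanish unless $a=t^2+cu$ is prime to $f$. Let $J$ be smooth and supported in $[-\frac18,\frac18]\times[\frac12,2]$.

For $\ell\sim L$, let $\chi_\ell$ be a character modulo $q=Q\ell$. For a primitive vector $\xi\in(\ZZ/q\ZZ)^2$ and $\tau\in\RR$, put
\[
B(t,c)=\chi_\ell(z)\,\varpi(t,c)\,e\Big(\frac{\ell^3\bar a}{fc}\Big)J\Big(M\Big(\frac tc-\tau\Big),\frac cC\Big)
\]
if $t$ and $c$ are coprime and $(t,c)\equiv z\xi\bmod q$ for some $z$. Put $B(t,c)=0$ otherwise. Finally, for $m\sim L$, let
\[
\mathcal Z=\sum_{t,c}B(t,c)\,e\Big(\frac{m^3(2\tau t-\tau^2c)}f+\zeta c\Big).
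\]

\begin{theorem}\label{key}
Let $N=C^2/QLM$. Averaging over $m,\ell\sim L$, over $\xi$ and over $\tau\in[0,f]$, we have
\[
\Av|\mathcal Z|^2\lsa(QL)^{1/2}N.
\]
The implied constant depends on $J$ through finitely many derivatives.
\end{theorem}

The sum $\mathcal Z$ has $O(N)$ terms on average, so this is square root cancellation up to a factor $(QL)^{1/4}$. We prove it in Section \ref{arcs}.

\begin{proof}[Proof of Theorem \ref{klo}]
We open the square and apply Poisson summation in $n$. With $q_i=gk_i^2$, we obtain a sum over $(b_1,b_2)\in\ZZ^2/(q_1,q_2)\ZZ$, weighted by
\begin{equation}\label{nintegral}
\int\Psi_{\ell_1}(n,k_1)\overline{\Psi_{\ell_2}(n,k_2)}\,e\Big(\frac{nh}{rq_1q_2}\Big)dn,\qquad h=r(b_1q_2-b_2q_1).
\end{equation}
If $h=0$, then $k_1=k_2$ and $b_1=b_2$. Extending $\overline{rb_1}$ to all residues by positivity, we bound these terms by
\[
\lsa PgK^2\,\#\{(k,\ell_1,\ell_2):k\mid\ell_1^3-\ell_2^3\}\lsa PgK^2(KL+L^2),
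\]
which is admissible. By symmetry it remains to treat $h>0$.

\medskip\noindent\emph{Reciprocity.} Choose $\gamma_i=\left(\begin{smallmatrix}rb_i&*\\q_i&\beta_i\end{smallmatrix}\right)\in SL_2(\ZZ)$, and write $\gamma_1^{-1}\gamma_2=\left(\begin{smallmatrix}a&*\\h&\bar a\end{smallmatrix}\right)$. Then $q_2=aq_1+h\beta_1$ and $q_1=\bar aq_2-h\beta_2$, so that
\[
\frac{\ell_1^3\beta_1}{q_1}-\frac{\ell_2^3\beta_2}{q_2}=-\frac{\ell_1^3a+\ell_2^3\bar a}h+\frac1h\Big(\frac{\ell_1^3q_2}{q_1}+\frac{\ell_2^3q_1}{q_2}\Big).
\]
Let $h$ be a multiple of $r$, and recall that $(r,q_1q_2)=1$. The pairs $(b_1,b_2)$ with this value of $h$ correspond bijectively to the units $a\bmod h$ for which $(q_2-aq_1)/h$ is an integer prime to $q_1$.

Replace $k_i$ by $dk_i$, where now $(k_1,k_2)=1$. Put $f_0=gd^2$ and $h=f_0c_1$, so that $r\mid c_1$. The condition on $a$ says that $(k_2^2-ak_1^2)/c_1$ is an integer prime to $f_0$. We detect this by M\"obius inversion over $d_1\mid f_0$. The congruence $k_2^2\equiv ak_1^2\bmod d_1c_1$ holds exactly when $k_2\equiv t'k_1$ for a square root $t'$ of $a$ modulo $d_1c_1$, and this root is then unique.

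Next we remove the condition $(k_1,k_2)=1$ by M\"obius inversion, replacing $k_i$ by $d_2k_i$. We fix $d_3=(d_2,d_1c_1)$, and put
\[
c=\frac{d_1c_1}{d_3},\qquad f=\frac{f_0d_3}{d_1},\qquad K'=\frac K{dd_2},
\]
so that $h=fc$. The conditions on $c$ are $rd_1\mid cd_3$ and $(c,d_2/d_3)=1$. Their indicator is a combination of additive characters $e(\zeta_0c)$ with total mass $\lsa1$.

We restrict smoothly to $3C/4\le c\le3C/2$, and conjugate if necessary. For each $(d,d_2)$ we are left with a combination, of total mass $\lsa P$, of sums
\begin{multline*}
\mathcal T=\sum_{\ell_1,\ell_2}\sum_ce(\zeta_0c)\sideset{}{^*}\sum_{t\bmod c}\ \sideset{}{^*}\sum_{\substack{a\bmod fc\\a\equiv t^2\bmod c}}\varpi\cdot e\Big(\frac{\ell_1^3a+\ell_2^3\bar a}{fc}\Big)\\
\times\sum_{k_2\equiv tk_1\bmod c}\chi_1(k_1)\chi_2(k_2)\Omega(k_1,k_2,c).
\end{multline*}
Here $\chi_i$ is $\chi_{\ell_i}$ or its conjugate, and $\Omega$, which also depends on $\ell_1,\ell_2$, is smooth and supported on $k_i\asymp K'$. The weight $\varpi\lsa1$ is $\eta(a)$ times the number of lifts of $t$ to a square root of $a$ modulo $cd_3$. It involves only the primes dividing $f$. If $a=t^2+cu$, it depends only on $t,c,u$ modulo $f$.

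We claim that
\begin{equation}\label{Tbound}
\mathcal T\lsa f^{1/2}K'^2L_1^{7/2}+Q^{3/4}K'L_1^{23/4}(1+\Theta)^{-1/2}.
\end{equation}
Since $f\le gd^2d_2$, summing \eqref{Tbound} over $d$ and $d_2$ proves the theorem.

\medskip\noindent\emph{The weight $\Omega$.} The integral \eqref{nintegral} is negligible unless $fC\lsa rg^2K^4(1+\Theta)/P$, that is, unless $fC(1+\Theta)\lsa L_1^3$. Put
\[
L_2=X^\eps L_1,\qquad T=\frac{L_2^3}{fC}\ge1,\qquad M=\frac{L_2^6}{fL^3}\ge CT.
\]
Then \eqref{hyp} holds, and $L^3C\le fM^2$. We have $\Omega\lsa1$, and each application of $k_2\partial/\partial k_2$ or $c\,\partial/\partial c$ costs a factor $\lsa1+\Theta+L^3/fC\lsa L_1^3/fC$. Moreover
\begin{equation}\label{Omega2}
\iint|\Omega(k_1,x,c)|^2\,dx\,dc\lsa\frac{K'C}{1+\Theta}.
\end{equation}
To see this, note that $|\Omega|\le|\int U(v)e(\alpha\sqrt v+\beta v)\,dv|$, with $U$ flat and supported on $v\asymp1$. Here $U$ and $\alpha$ are independent of $c$, we have $|\partial\alpha/\partial x|\asymp\Theta/K'$, and $\beta$ is proportional to $c$, say $|\beta|\asymp\beta_0$. The integral is negligible unless $|\alpha|\lsa1+\beta_0$, which confines $x$ to a set of measure $\lsa K'(1+\beta_0)/(1+\Theta)$. For each $x$, the integral over $c$ is $\lsa C/(1+\beta_0)$, by Plancherel's formula if $\beta_0>1$. This proves \eqref{Omega2}.

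Let $q=Q\ell_2$ and $k=k_1$. By Poisson summation, up to a negligible error,
\begin{equation}\label{poissonk}
\sum_{k_2\equiv tk\bmod c}\chi_2(k_2)\Omega(k,k_2,c)=\sum_{|\nu|\le qCT/K'}G(t,c;k,\nu)\,e\Big(\frac{\nu kt}{qc}\Big)\Omega^*(k,\nu,c),
\end{equation}
where
\[
G(t,c;k,\nu)=\Av_{j\bmod q}\chi_2(tk-cj)e\Big(\frac{-\nu j}q\Big),\quad\Omega^*=\frac1c\int\Omega(k,x,c)e\Big(\frac{-\nu x}{qc}\Big)dx.
\]
Let $q'$ be the reduced denominator of $\nu/q$. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{\nu\bmod q}|G|^2\le1,\qquad\sum_{\nu:\ q'\text{ fixed}}|\Omega^*|^2\ll\frac{q'C+K'}{C^2}\int|\Omega(k,x,c)|^2dx.
\end{equation}
We call $\nu$ \emph{minor} if $\nu\ne0$ and $q'C>K'$, and \emph{major} otherwise.

\medskip\noindent\emph{Major frequencies.} For these, \eqref{parseval} and the trivial bound at $\nu=0$ give $\sum_\nu|G\,\Omega^*|\lsa T^{1/2}K'/C$. Write $c=c_0c'$, where $c'$ is the product of the primes $p\|c$ with $p\nmid fq$. We have
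\[
G(t,c;k,\nu)e\Big(\frac{\nu kt}{qc}\Big)=\frac1q\sum_{\substack{x\bmod qc\\x\equiv tk\bmod c}}\chi_2(x)e\Big(\frac{\nu x}{qc}\Big),
\]
which is a function of $t\bmod c_0$ times an additive character of $t\bmod c'$. The sum over $t$ and $a$ therefore has, at each $p\mid c'$, a factor
\[
\sideset{}{^*}\sum_{t\bmod p}e\Big(\frac{a_1t^2+a_2\bar t^2+a_3t}p\Big),\qquad p\nmid2a_2.
\]
By Weil's bound this is at most $4\sqrt p$. We estimate the rest trivially, and use $\sum_{c\asymp C}c_0^{1/2}\lsa C$. The contribution to $\mathcal T$ is
\[
\lsa L^2K'\cdot fC^{3/2}\cdot T^{1/2}K'/C\lsa f^{1/2}K'^2L_1^{7/2}.
\]

\medskip\noindent\emph{Minor frequencies.} In \eqref{poissonk} we have $|\nu k/q|\ll M$. Choose a fixed smooth $J_1\ge0$, with support so close to $0$ that $|\widehat J_1(\nu k/qM)|\gg1$ throughout. Put
\[
\mathcal R(\xi,\tau,\zeta)=\sum_k\sum_{\nu\text{ minor}}\chi_1(k)G(\xi;k,\nu)\frac{e(\nu k\tau/q)}{\widehat J_1(\nu k/qM)}\int\Omega^*(k,\nu,c)e(-\zeta c)\,dc.
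\]
By Fourier inversion, the minor part of the sum over $k_1,k_2$ is
\begin{equation}\label{inversion}
M\iint\mathcal R((t,c),\tau,\zeta)\,J_1\Big(M\Big(\frac tc-\tau\Big)\Big)e(\zeta c)\,d\tau\,d\zeta,
\end{equation}
and we may truncate to $|\zeta|\lsa T/C$. The definition of $G$ shows that, for units $z\bmod q$,
\[
\mathcal R(z\xi,\tau,\zeta)=\chi_2(z)\mathcal R(\xi,\tau,\zeta),\qquad\mathcal R((\xi_1+\xi_2,\xi_2),\tau+1,\zeta)=\mathcal R(\xi,\tau,\zeta).
\]
In particular the mean of $|\mathcal R|^2$ over primitive $\xi$ has period $1$ in $\tau$, and we may compute its average over $[0,q]$.

Multiplying $\xi_2$ by units shows that $\Av_\xi|G(\xi;k,\nu)|^2$ depends on $\nu$ only through $q'$. By \eqref{parseval} it is then at most $1/\varphi(q')$. Orthogonality in $\tau$, the divisor bound for $\nu k$, and Plancherel's formula in $\zeta$ now give
\begin{equation}\label{Rbound}
\int\Av_{\xi,\tau}|\mathcal R|^2d\zeta\lsa\sum_k\sum_{\nu\text{ minor}}\frac1{q'}\int|\Omega^*|^2dc\lsa\frac{K'^2}{1+\Theta},
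\end{equation}
where the last step uses \eqref{parseval} and \eqref{Omega2}.

We insert \eqref{inversion} in $\mathcal T$, keeping a redundant smooth cutoff in $c/C$. We write $a=t^2+cu$ with $u\bmod f$, and average over $t\bmod fc$. By periodicity this unfolds to $t\in\ZZ$ and $\tau\in[0,f]$. We also have
\[
\frac{\ell_1^3a}{fc}=\frac{\ell_1^3u}f+\frac{\ell_1^3(2\tau t-\tau^2c)}f+\frac{\ell_1^3C}{fM^2}\cdot\frac cC\cdot M^2\Big(\frac tc-\tau\Big)^2.
\]
As $\ell_1^3C/fM^2\le8$, a Taylor expansion separates $\ell_1$ from the last term at bounded cost. Finally we group the vectors $(t,c)$ according to the line that they span modulo $q$. There are $\lsa QL$ lines, and on the line through $\xi$ the sum is $\mathcal R(\xi,\tau,\zeta)$ times a sum $\mathcal Z$, with $m=\ell_1$ and $\ell=\ell_2$.

Cauchy's inequality, Theorem \ref{key} and \eqref{Rbound} bound the contribution to $\mathcal T$ by
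\[
\lsa fL^2\cdot QLM\cdot(QL)^{1/4}N^{1/2}\Big(\frac TC\Big)^{1/2}\frac{K'}{(1+\Theta)^{1/2}}=\frac{Q^{3/4}L^{5/4}L_2^{9/2}K'}{(1+\Theta)^{1/2}}.
\]
This proves \eqref{Tbound}.
\end{proof}

\section{Exponential sums over short arcs}\label{arcs}

We keep the notation of Theorem \ref{key}. Let $\Lambda_\xi=\ZZ\xi+q\ZZ^2$. As $\xi$ varies, $\Lambda_\xi$ runs uniformly over the $I(q)=q\prod_{p\mid q}(1+1/p)$ sublattices of $\ZZ^2$ with cyclic quotient of order $q$.

For a finitely supported function $B$ on $\ZZ^2$, put
\[
Y(\mathbf d)=\sum_{\mathbf x}B(\mathbf x+\mathbf d)\overline{B(\mathbf x)},\qquad\|B\|^4=\sum_{\mathbf d}|Y(\mathbf d)|^2=\int_{[0,1]^2}|\widehat B|^4.
\]
This is a norm. It is unchanged when $B$ is multiplied by an additive character, or is written in a basis of a lattice containing its support. Its fourth power is a sum over the \emph{parallelograms} $\vv_1-\vv_2-\vv_3+\vv_4=0$. For a function $\theta$, we write $\Delta\theta=\theta(\vv_1)-\theta(\vv_2)-\theta(\vv_3)+\theta(\vv_4)$.

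We need three lemmas. The first exploits the average over $m$, and the other two the average over $\ell$.

\begin{lemma}\label{weyl}
Let $H(s,z)=\Av_{m\sim L}e(m^3(2\tau s-\tau^2z)/f)$. Then
\[
\Av_{\xi,\tau}\sum_{\substack{(s,z)\in\Lambda_\xi,\ 0<|z|\le2C\\|s-\tau z|\le C/M}}|H(s,z)|^2\lsa N(L^{-1}+C^{-1/2}).
\]
\end{lemma}

\begin{proof}
A vector with $(s,z,q)=d$ lies in a proportion $1/I(q/d)\le d/q$ of the lattices. We replace it by $(ds,dz)$ and put $v=s-\tau z$, so that the phase is $dm^3(s^2-v^2)/fz$. The average over $\tau$ and the sum over $s$ become an average over $s\bmod fz$ and an integral over $|v|\le C/dM$.

We expand the square. For $n=d(m^3-m'^3)\ne0$, the Gauss sum $\Av_se(ns^2/fz)$ is $O((n,z)^{1/2}|z|^{-1/2})$, and the sum of this over $z$ is $\lsa C^{1/2}$. The terms $m=m'$ give $O(C/L)$. The total is
\[
\lsa\sum_{d\mid q}\frac dq\cdot\frac C{dM}\Big(\frac CL+C^{1/2}\Big)\lsa N(L^{-1}+C^{-1/2}).\qedhere
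\]
\end{proof}

Let $V\ge1$ and $1\le\lambda\ll V$, and put $V_1=V/\lambda$ and $V_2=V\lambda$. Let $\mathcal B$ be the set of primitive vectors $\vv=(x,y)$ with $x\ne0$ and $\max(|x|/V_1,|y|/V_2)\asymp1$, the implied constants being fixed. For each $\vv\in\mathcal B$ choose an integer vector $\vv'=(x',y')$ with $xy'-yx'=1$. We can write $\vv'=\tau_0\vv+\mathbf r$ with $\tau_0$ real, where $\mathbf r$ is whichever of $(0,1/x)$ and $(-1/y,0)$ satisfies $r_1\ll1/V_2$ and $r_2\ll1/V_1$. Then, for $\ww\in\RR^2$,
\begin{equation}\label{linear}
\frac{(\ww\cdot\vv')^2}{\ww\cdot\vv}=\ww\cdot\theta(\vv)+\frac{(\ww\cdot\mathbf r)^2}{\ww\cdot\vv},\qquad\theta(\vv)=\tau_0^2\vv+2\tau_0\mathbf r.
\end{equation}
The first coordinate of $\theta$ is
\begin{equation}\label{theta1}
\theta_1(\vv)=\frac{x'^2-r_1^2}x\equiv\frac{\bar y^2}x+O\Big(\frac1{|x|V_2^2}\Big)\pmod1.
\end{equation}

\begin{lemma}\label{spacing}
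Let $\Phi(n)=\sum e(n\Delta\theta_1)$, the sum being over the parallelograms in $\mathcal B$. Then $0\le\Phi(n)\ll V^6$, and for $n_0\ge V^3$,
\[
\sum_{|n|\le n_0}\Phi(n)\lsa n_0\lambda^2V^4.
\]
\end{lemma}

\begin{proof}
We have $\Phi(n)=\|\mathbf 1_{\mathcal B}\,e(n\theta_1)\|^4$, which gives the first assertion. By positivity we may insert a majorant in $n$ whose Fourier transform is compactly supported. It then suffices to show that there are $\lsa V_1V_2^3$ parallelograms with $\Delta\theta_1$ within $V^{-3}$ of an integer.

Fix $x_1,\dots,x_4$, let $[x]$ be their least common multiple, and let $x_0=\min|x_i|$. Put $a_i=\bar y_i^2\bmod x_i$. By \eqref{theta1}, $\sum\pm a_i/x_i$ is within $O(V^{-3}+1/x_0V_2^2)$ of an integer. This sum defines a homomorphism from $\prod\ZZ/x_i\ZZ$ onto a cyclic group of order $[x]$. The number of possible $(a_i)$ is therefore
\[
\ll|x_1x_2x_3x_4|\Big(\frac1{[x]}+\frac1{V^3}+\frac1{x_0V_2^2}\Big).
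\]
Each $a_i$ leaves $\lsa V_2/|x_i|$ values of $y_i$. We use this for three indices, omitting one with $|x_i|=x_0$, for which $y_i$ is then determined. There are $O(V_1^3)$ choices of $(x_i)$, and $\sum1/[x]\lsa1$ by the divisor bound. The count is thus
\[
\lsa V_1V_2^3+V_1^4V_2^3V^{-3}+V_1^3V_2\ll V_1V_2^3.\qedhere
\]
\end{proof}

\begin{lemma}\label{energy}
If $N>L$, then $\Av_{\ell,\xi,\tau}\|B\|^4\lsa QL^2N$.
\end{lemma}

\begin{proof}
Put $V=N^{1/2}$, $W=C/V=(QLM)^{1/2}$ and $F=fQ^2$. By \eqref{hyp},
\[
L^{1/2}<V\le L,\qquad R:=\frac{LW}{FV^3}=\frac{L^3M^2}{fC^3}\ge1.
\]
The function $\Av_\xi\|B\|^4$ has period $f$ in $\tau$, so we may average over $\tau\in[0,F]$.

\medskip\noindent\emph{Reduced bases.} Give $\RR^2$ the norm $|(t,c)|_\tau=W^{-1}\max(M|t-\tau c|,|c|)$. Its unit ball has area $\asymp q$. By Minkowski's theorem, the successive minima of $\Lambda_\xi$ are $\asymp\lambda^{-1}$ and $\asymp\lambda$, for some power of two $\lambda\ge1$.

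Call a basis $\mathsf g=(\mathbf e_1\ \mathbf e_2)$ of $\Lambda_\xi$, of determinant $q$, \emph{admissible} if $|\mathbf e_1|_\tau\ll\lambda$ and $|\mathbf e_2|_\tau\ll\lambda^{-1}$. Adding multiples of $\mathbf e_2$ to $\mathbf e_1$ gives $\gg\lambda^2$ admissible bases. Their bottom rows $\ww=(w_1,w_2)$ satisfy
\begin{equation}\label{wbox}
w_1\ll W\lambda,\qquad w_2\ll W/\lambda.
\end{equation}
Since $\det\mathsf g=q$, we also have $\max(|w_1|/\lambda,\lambda|w_2|)\gg W$. So, for given $\lambda$, a matrix $\mathsf g$ is admissible only for $\tau$ in an interval of length $O(1/M)$.

Write $(t,c)=\mathsf g\vv$, so that $c=\ww\cdot\vv$. On the support of $B$, Cramer's rule and $c\asymp C$ show that $\vv\in\mathcal B$, apart from at most one point with $x=0$. In particular $\|B\|\ll1$ unless $\lambda\ll V$.

The cutoff $J$ is a fixed smooth, compactly supported function of $M(t-\tau c)/C$ and $c/C$. It is thus an integral of additive characters of $(t,c)$ with bounded total mass. Hence $\|B\|\ll1+\|B_{\mathsf g}\|$, where $B_{\mathsf g}$ is the function $B(\mathsf g\vv)$ on $\mathcal B$, with $J$ replaced by $J_0(c/C)$. Here $J_0$ is smooth, equal to $1$ on $[\frac12,2]$, and supported in $[\frac14,4]$. Up to a unimodular constant, $B_{\mathsf g}$ depends only on $\mathsf g$. It follows that
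\begin{equation}\label{unfold}
\Av_{\xi,\tau}\|B\|^4\ll1+\sum_\lambda\frac1{\lambda^2I(q)FM}\sum_{\mathsf g}\|B_{\mathsf g}\|^4.
\end{equation}
Here $\mathsf g$ runs over the matrices of determinant $q$ with coprime entries which satisfy \eqref{wbox}, modulo left multiplication by powers of $\left(\begin{smallmatrix}1&F\\0&1\end{smallmatrix}\right)$.

\medskip\noindent\emph{The sum over $\mathsf g$.} The row lattice $\Lambda'$ of $\mathsf g$ is again one of the $I(q)$ lattices. The matrices with given $\Lambda'$ form at most $F^3$ cosets $\Gamma(F)\mathsf g_0$, where $\Gamma(F)$ is the principal congruence subgroup of $SL_2(\ZZ)$. Within a coset, the class of $\mathsf g$ is determined by $\ww\in\ww_0+F\Lambda'$. We claim that
\begin{equation}\label{shape}
B_{\mathsf g}(\vv)=\beta(\vv)\,e\Big(\frac\ell F\frac{(\ww\cdot\vv')^2}{\ww\cdot\vv}\Big)J_0\Big(\frac{\ww\cdot\vv}C\Big),
\end{equation}
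where $|\beta|\le1$ and $\beta$ depends only on the coset.

To prove this, write $\mathsf g=\gamma_1\mathsf g_0$ with $\gamma_1\in\Gamma(F)$, and take $\xi=\gamma_1\xi_0$, where $\xi_0$ corresponds to $\mathsf g_0$. Neither the primitivity of $\mathsf g\vv$ nor the scalar $z$ depends on $\gamma_1$. In the primitive case, complete $\mathsf g_0\vv$ to a matrix $\gamma_0\in SL_2(\ZZ)$, and write $\gamma_1\gamma_0=\left(\begin{smallmatrix}t&s\\c&t'\end{smallmatrix}\right)$. This matrix is constant modulo $F$, so $\varpi(t,c)$ is constant. The inverse of $a=t^2+cu$ modulo $fc$ is $t'^2+cu'$, where
\[
au'\equiv-(2s+s^2c+ut'^2)\pmod f,
\]
so $u'\bmod f$ is constant too. Finally $\gamma_0^{-1}\mathsf g_0\vv'=(j,q)$ for some integer $j$, and hence $\ww\cdot\vv'=jc+qt'$. Since $q=Q\ell$, we get
\[
\frac{\ell^3t'^2}{fc}=\frac\ell F\Big(\frac{(\ww\cdot\vv')^2}{\ww\cdot\vv}-2j\,\ww\cdot\vv'+j^2\,\ww\cdot\vv\Big).
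\]
The last two terms are constant modulo $1$, which proves \eqref{shape}.

Using \eqref{shape} and positivity, we extend the sum to all $\ww\in\ww_0+F\Lambda'$, with a smooth majorant of the box \eqref{wbox}. We then expand over parallelograms. The last term of \eqref{linear}, multiplied by $\ell/F$, is $O(R)$, and so are its derivatives at the scale of the box. Put $\eta=FR/W=L/V^3$. By Poisson summation, the sum over $\ww$ is, up to a negligible error, $O(W^2/F^2q)$ times the number of points $\mathbf a$ in the dual lattice of $\Lambda'$ with
\[
|\ell\Delta\theta_1-a_1|\le X^\eps\eta/\lambda,\qquad|\ell\Delta\theta_2-a_2|\le X^\eps\eta\lambda.
\]
A point of order $d\mid q$ in $\QQ^2/\ZZ^2$ lies in a proportion $1/I(d)\le1/d$ of these dual lattices. For each $d$ there are $\lsa1+q\eta\lambda$ choices of $a_2\in d^{-1}\ZZ$. Since $W^2\asymp qM$, the term of \eqref{unfold} indexed by $\lambda$ is
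\[
\lsa\frac{1+q\eta\lambda}{\lambda^2}\sum_{d\mid q}\frac1d\sum_{\text{parallelograms}}\#\{a\in\ZZ:|d\ell\Delta\theta_1-a|\le X^\eps d\eta/\lambda\}.
\]

\medskip\noindent\emph{The average over $\ell$.} We majorise the last condition by a function with compactly supported Fourier transform, and apply Poisson summation in $a$. This gives the bound
\[
\lsa\frac{1+QL\eta\lambda}{\lambda^2}\cdot\frac\eta\lambda\sum_{d\mid q}\ \sum_{|j|\le\lambda/d\eta}\Phi(jd\ell).
\]
As $\ell\sim L$ varies, each non-zero integer $n=jd\ell$ occurs $\lsa1$ times, and $|n|\le2\lambda V^3$. Since $\Phi\ge0$, Lemma \ref{spacing} bounds the average over $\ell$ by
\[
\lsa\frac1{\lambda^2}\Big(1+\frac{QL^2\lambda}{V^3}\Big)\Big(\frac{LV^3}\lambda+\lambda^2V^4\Big)\ll LV^3+V^4+QL^3+QL^2\lambda V.
\]
Each term is $O(QL^2V^2)$, because $\lambda\ll V$ and $L^{1/2}<V\le L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
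Each primitive vector lies in exactly one of the $I(q)$ lattices, so the support of $B$ has $O(N)$ points on average. Two distinct points of the support give fractions $t/c$ at distance at least $q/4C^2$, so there are never more than $O(1+N)$ of them. Hence
\[
\Av Y(0)\ll N,\qquad\Av|\mathcal Z|^2\ll N(1+N),\qquad\Av\|B\|^4\ll N(1+N)^2.
\]
This settles the case $N\le1$. In general,
\[
\Av_m|\mathcal Z|^2=\sum_{s,z}Y(s,z)H(s,z)e(\zeta z).
\]
The function $Y$ is supported on the vectors of $\Lambda_\xi$ with $|z|\le2C$ and $|s-\tau z|\le C/2M<1$, so $z=0$ forces $s=0$. Cauchy's inequality and Lemma \ref{weyl} give
\[
\Av|\mathcal Z|^2\lsa N+\Big(N(L^{-1}+C^{-1/2})\Av\|B\|^4\Big)^{1/2}.
\]
By \eqref{hyp} we have $C\ge LN$. If $1<N\le L$, then $L^{-1}+C^{-1/2}\le2/N$, and the right side is $\ll N^{3/2}\le L^{1/2}N$. If $N>L$, then $C\ge L^2$, and the right side is $\lsa(QL)^{1/2}N$ by Lemma \ref{energy}.
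\end{proof}

\end{document}
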